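\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Res}{Res}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}

\title{\bf Last Sheet Decomposition and Spin Systems on Planar Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the general three-state spin system on planar maps with bounded face degrees, as well as the Potts model with any number of states in an arbitrary external field. The solution is a finite system of equations, without catalytic variable, whose coefficients count uncoloured planar constellations. It follows that all these generating functions are differentially algebraic, and that every three-state system on triangulations is algebraic. The proof rests on a decomposition of constellations inspired by Contat's last car decomposition \cite{Con22}.
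\end{abstract}

\section{Introduction}

Removing the root edge of a planar map, as Tutte did in \cite{Tut63}, leads to equations with an auxiliary \emph{catalytic} variable. For triangulations and quadrangulations, Contat \cite{Con22} dispenses with this variable thanks to a ``last car decomposition'': she subtracts $1$ from the labels along a branch of the peeling tree, and cuts wherever the label $0$ appears. She asks whether other models can be treated, and whether such equations can be solved explicitly. In this work we obtain explicit equations without catalytic variable for maps carrying a spin system. The decomposition is applied to a different family of objects, the planar constellations, which turn out to govern the solution.

\paragraph{Spin systems on planar maps.}
Fix $N\ge1$ and integers $m_1,\dots,m_N\ge1$. A \emph{spin system with $N$ states} consists of a symmetric $N\times N$ matrix $J$ and of weights $g_{c,k}$, for $1\le c\le N$ and $1\le k\le m_c+1$. We put a spin in $\{1,\dots,N\}$ on each face of a rooted planar map, loops and multiple edges being allowed. The weights are:
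\begin{itemize}
\item $t$ for each vertex;
\item $J_{cc'}$ for each edge with spins $c$ and $c'$ on its two sides;
\item $g_{c,k}$ for each non-root face of spin $c$ and degree $k$ (and $0$ if $k>m_c+1$).
\end{itemize}
Let $M_{c,k}$ be the total weight of the maps whose root face has spin $c$ and degree $k$, with $M_{c,0}=t$. This is a power series in the $g$'s whose coefficients are polynomials in $t$ and $J$. By duality, one may equally put the spins on the vertices of maps with bounded vertex degrees.

For $N=1$ \cite{BDG02} and $N=2$ \cite{BK87,BMS02} these series are algebraic and well understood. For $N\ge3$, the solutions we know of require a special structure. One such structure is the chain of matrices \cite{Eyn03}, where $J^{-1}$ is tridiagonal. The other is invariance under permutations of the colours. The latter case starts with Tutte's chromatic sums \cite{Tut82}, and has been much studied with matrix integrals \cite{Kaz88,Dau95,EB99,ZJ00,ANW16}. Bernardi and Bousquet-M\'elou \cite{BBM11,BBM17} proved that the symmetric Potts model on triangulations is differentially algebraic, and algebraic for three colours. The algebraic equation for three colours was found only recently \cite{BMN25}. We are not aware of any solution of the general three-state model, even on triangulations.

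We say that the system is \emph{of Potts type} if
\[ J_{cc'}=b+a_c\,\mathbf 1_{c=c'}. \]
No symmetry is imposed on the $a_c$ or the $g_{c,k}$, so this includes the Potts model in any external field. It also includes the generic three-state system. Indeed, replacing $J_{cc'}$ by $\beta_c\beta_{c'}J_{cc'}$ and $g_{c,k}$ by $\beta_c^{-k}g_{c,k}$ only multiplies $M_{c,k}$ by $\beta_c^k$. When $N=3$ and $J_{12}J_{13}J_{23}\ne0$, we can choose the $\beta_c$ so that all off-diagonal entries become $1$.

\paragraph{Constellations.}
A \emph{constellation} with $d$ sheets is a tuple $(\sigma_1,\dots,\sigma_N)$ of permutations of a $d$-element set which acts transitively and satisfies $\sigma_1\cdots\sigma_N=\mathrm{id}$, see \cite{BMS00}. Write $|\sigma|$ for $d$ minus the number of cycles of $\sigma$. The Riemann--Hurwitz formula gives $\sum_c|\sigma_c|\ge2d-2$, and the constellation is \emph{planar} when equality holds. We set
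\[
\bH=\sum_{d\ge1}\frac{Q^d}{d!}\sum_{(\sigma_1,\dots,\sigma_N)}\ \prod_{c=1}^N\ \prod_{r\ge1}p_{c,r}^{\#\{\text{cycles of length $r$ of }\sigma_c\}},
\]
where the inner sum is over planar constellations on $\{1,\dots,d\}$.

\paragraph{The solution.}
Consider a system of Potts type, where $b$ and the $a_c$ are non-zero elements of a field $\Bbbk$ of characteristic $0$. Put
\[
G_c(x)=\sum_kg_{c,k}x^{k-1},\qquad \kappa=\frac1b+\sum_c\frac1{a_c},\qquad D=\kappa\,Q\frac{\partial}{\partial Q}-\sum_c\frac1{a_c}\frac{\partial}{\partial p_{c,1}},
\]
and, with new variables $s_1,\dots,s_N$,
\[
x_c(z)=z+s_c+a_c\sum_{r\ge1}\frac{\partial(D\bH)}{\partial p_{c,r}}z^{-r},\qquad
y_c(z)=\sum_{r\ge1}p_{c,r}z^r+\sum_{r\ge1}r\frac{\partial\bH}{\partial p_{c,r}}z^{-r}.
\]

\begin{theorem}\label{thm:main}
There are unique power series $Q$, $s_c$, $p_{c,r}$ in $t$ and the $g$'s, with constant terms $0$, $0$, $\mathbf 1_{r=1}$, such that
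\begin{equation}\label{eq:system}
p_{c,r}=\mathbf 1_{r=1}-a_c[z^r]G_c(x_c(z)),\qquad
s_c=\sum_{c'}J_{cc'}[z^0]G_{c'}(x_{c'}(z)),\qquad
t=Q\frac{\partial(D\bH)}{\partial Q}.
\end{equation}
For this solution and all $k\ge0$,
\begin{equation}\label{eq:answer}
\frac{\partial M_{c,k}}{\partial t}=[z^0]\,x_c(z)^k
\qquad\text{and}\qquad
M_{c,k}=\frac1{(k+1)a_c}[z^{-1}]\,x_c(z)^{k+1}y_c'(z).
\end{equation}
\end{theorem}

The first equation forces $p_{c,r}=0$ for $r>m_c$. The system is therefore finite, and it only involves constellations in which the cycles of $\sigma_c$ have length at most $m_c$. For $N=1$ we have $\bH=Qp_{1,1}$, and we recover the equations of \cite{BDG02}.

\paragraph{Three states.}
For three-state systems on triangulations, only five constellations remain up to relabelling:
\begin{equation}\label{eq:D4}
\bH=Q\,p_{1,1}p_{2,1}p_{3,1}+\frac{Q^2}2\big(p_{1,1}^2p_{2,2}p_{3,2}+p_{1,2}p_{2,1}^2p_{3,2}+p_{1,2}p_{2,2}p_{3,1}^2\big)+\frac{Q^4}4p_{1,2}^2p_{2,2}^2p_{3,2}^2 .
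\end{equation}
Thus \eqref{eq:system} is a small polynomial system. In general we have the following.

\begin{theorem}\label{thm:nature}
Consider a three-state system with an arbitrary symmetric matrix $J$, or a system of Potts type with any number of states. The parameters of $J$ may be indeterminates or complex numbers.
\begin{enumerate}
\item Each $M_{c,k}$ satisfies a non-trivial polynomial differential equation in $t$.
\item If $\sum_c(1-1/m_c)<2$, each $M_{c,k}$ is algebraic.
\end{enumerate}
Both statements remain true when the $g$'s take complex values with $g_{c,1}=g_{c,2}=0$.
\end{theorem}

For three states, the second item covers the maximal face degrees $(3,3,k)$ for every $k$, as well as $(3,4,4)$, $(3,4,5)$ and $(3,4,6)$. It fails for $(4,4,4)$, since properly $3$-coloured quadrangulations have a transcendental generating function \cite{BMEP20}.

\paragraph{Chromatic sums.}
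Let $\mathfrak T(w)=q(q-1)w^2+q(q-1)(q-2)w^3+\cdots$ count rooted triangulations with a proper $q$-colouring of their vertices, by number of vertices. The single edge is included. Tutte \cite{Tut82} characterized $\mathfrak T$ by a differential equation. Theorem \ref{thm:main} expresses it by one Lagrange inversion.

\begin{corollary}\label{cor:tutte}
Let $d!\,\eta_d$ be the number of planar constellations $(\sigma_1,\dots,\sigma_q)$ on $\{1,\dots,d\}$ with $\sigma_c^2=\mathrm{id}$ for all $c$, and let $e_d=(q-4)d+4$. Then
\[
\mathfrak T'(w)=-2\sum_{d\ge1}e_d(e_d-1)\,\eta_d\,Q^d,\qquad\text{where}\qquad qw=-\sum_{d\ge1}d\,e_d\,\eta_d\,Q^d .
\]
For $q=4$, the number $\eta_d$ is the sum of the divisors of $d$.
\end{corollary}

\section{``Last Sheet'' decomposition of constellations}\label{sec:sheet}

From now on we set $p_{c,r}=0$ for $r>m_c$, after all derivatives of $\bH$ have been taken. Let $A_{c,r}=r\,\partial\bH/\partial p_{c,r}$. This series counts planar constellations with a marked sheet lying in a cycle of length $r$ of $\sigma_c$, that cycle being unweighted. In particular it is divisible by $Q^r$.

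Let $R$ be a commutative $\mathbb Q$-algebra containing the $p_{c,r}$ and the inverses of the $p_{c,1}$, and let
\[ \cO=R[[y,Q]]\ \subset\ \cA=R((y))[[Q]]. \]
We write $[f]_{<0}$ and $[f]_{\ge0}$ for the negative and non-negative parts of a Laurent series, and $\Res f=[y^{-1}]f$. Since $y_c(z)=p_{c,1}z+O(z^2)$ modulo $Q$, the substitution $y=y_c(z)$ is an isomorphism from $\cA$ to $R((z))[[Q]]$, and it preserves residues of differential forms. We denote by $z_c=z_c(y)\in\cA$ the inverse series. The goal of this section is to relate the $N$ series $z_c$.

\begin{proposition}\label{prop:sheet}
There exists $Y\in\cA$ such that every $\rho_c=Y/z_c$ is an invertible element of $\cO$, and such that, with $\rho=\rho_1\cdots\rho_N$,
\begin{equation}\label{eq:Y}
Y=y-\big[Q\rho/Y\big]_{<0}.
\end{equation}
\end{proposition}

\subsection{Moving a transposition}

We single out one sheet, the ``last'' one, which we call $0$, and we record the lengths of its cycles.

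\medskip
\noindent\fbox{\parbox{0.97\textwidth}{\textbf{Constellations with a last sheet.} For $\ell_1,\dots,\ell_N\ge0$, let $Z(z^{\ell_1},\dots,z^{\ell_N})$ count the planar constellations on $\{0,1,\dots,n\}$, $n\ge0$, in which the cycle of $\sigma_c$ containing $0$ has length $\ell_c+1$ for every $c$. The weight is $Q^n/n!$, times a factor $p_{c,r}$ for each cycle of length $r$ of $\sigma_c$ not containing $0$.}}
\medskip

This series is divisible by $Q^{\max\ell_c}$, so $Z$ extends to an $R[[Q]]$-multilinear form on $R[[z,Q]]$. Put $\pi_c=\sum_{\ell\ge0}p_{c,\ell+1}z^\ell$. With $f$ in position $c$, we have
\begin{equation}\label{eq:Zbasic}
Z(1,\dots,f,\dots,1)=f(0),\qquad Q\,Z(\pi_1,\dots,f,\dots,\pi_N)=\sum_{\ell\ge0}A_{c,\ell+1}[z^\ell]f .
\end{equation}
The first identity holds because if $N-1$ of the permutations fix $0$, then so does the remaining one, and $n=0$. The second one is the description of $A_{c,r}$ given above. Define an operator $T_c$ on $R[[z,Q]]$ by $T_cf=[y_cf]_{\ge0}$, that is,
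\begin{equation}\label{eq:T}
T_cz^\ell=\sum_{r\ge1}p_{c,r}z^{\ell+r}+\sum_{r=1}^{\ell}A_{c,r}z^{\ell-r}.
\end{equation}

\begin{lemma}\label{lem:move}
The series $Z(f_1,\dots,T_cf_c,\dots,f_N)$ does not depend on $c$.
\end{lemma}

\begin{proof}
We may take $f_c=z^{\ell_c}$ for all $c$. Consider the planar constellations $(\sigma_1,\dots,\sigma_c,\tau,\sigma_{c+1},\dots,\sigma_N)$ in which $\tau=(0\ j)$ is a transposition involving the last sheet. The $\sigma$'s are constrained and weighted as in the definition of $Z$. Replace the pair $\sigma_c,\tau$ by the product $\sigma_c\tau$. There are two cases.
\begin{itemize}
\item The sheet $j$ lies in another cycle of $\sigma_c$ than $0$, say of length $r$. The two cycles merge, and the new tuple is again a planar constellation. The sheet $j$ is determined by $\sigma_c\tau$ and $r$. This gives the first sum in \eqref{eq:T}.
\item The sheet $j$ lies in the cycle of $0$. Then a cycle of some length $r\le\ell_c$, containing $j$, splits off, and the sum of the $|\cdot|$'s decreases by $2$. By Riemann--Hurwitz the new tuple is not transitive. It has exactly two orbits, those of $0$ and of $j$, and both are planar. The orbit of $j$ is counted by $A_{c,r}$. Conversely, any such pair of constellations can be glued back. This gives the second sum in \eqref{eq:T}.
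\end{itemize}
So these tuples are counted by $Z(\dots,T_cf_c,\dots)$. Absorbing $\tau$ into $\tau\sigma_{c+1}$ instead shows in the same way that they are counted by $Z(\dots,T_{c+1}f_{c+1},\dots)$.
\end{proof}

The sum of the transpositions $(0\ j)$ is a Jucys--Murphy element, and $T_c$ is a classical version of the Lax operator of Nazarov and Sklyanin \cite{NS13}.

\subsection{Cutting a walk at zero}

Give degree $1$ to $z$ and degree $2$ to $Q$. Then $T_c$ raises degrees by at least $1$, so $\varphi(T_c)$ makes sense for $\varphi\in\cO$. The map $\varphi\mapsto\varphi(T_c)1$ is a bijection from $\cO$ to $R[[z,Q]]$, because modulo $Q$ it is the substitution $y=\sum_rp_{c,r}z^r$. By Lemma \ref{lem:move} and \eqref{eq:Zbasic}, the linear form $\mu(\varphi)=(\varphi(T_c)1)(0)$ does not depend on $c$, and
\begin{equation}\label{eq:product}
Z\big(\varphi_1(T_1)1,\dots,\varphi_N(T_N)1\big)=\mu(\varphi_1\cdots\varphi_N).
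\end{equation}
We define $Y\in\cA$ by $1/Y=\sum_{k\ge0}\mu(y^k)y^{-k-1}$, so that $\mu(\varphi)=\Res(\varphi/Y)$. From now on, $\varphi_c\in\cO$ denotes the series with $\varphi_c(T_c)1=\pi_c$.

We shall twice use Spitzer's factorization \cite{Spi56}. For any Laurent series $f$ in $1/z$, taking logarithms gives
\begin{equation}\label{eq:WH}
\Big(1-\frac fy\Big)\exp\Big(\sum_{k\ge1}\frac{[f^k]_{\ge0}}{ky^k}\Big)\exp\Big(\sum_{k\ge1}\frac{[f^k]_{<0}}{ky^k}\Big)=1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:sheet}]
Fix $c$. By \eqref{eq:T}, $\mu(y^k)$ counts non-negative walks of $k$ steps from $0$ to $0$, where a step $+r$ has weight $p_{c,r}$ and a step $-r$ has weight $A_{c,r}$. Cutting these walks at their visits to $0$ gives $Y=y-\sum_{k\ge0}\beta_ky^{-k-1}$, where $\beta_k$ counts the walks of $k+2$ steps that visit $0$ only at their endpoints. As in the last car decomposition, subtracting $1$ from the inner positions of such a walk preserves the weights of its inner steps. Together with \eqref{eq:Zbasic} and \eqref{eq:product}, this gives
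\[
\beta_k=\sum_{\ell\ge0}A_{c,\ell+1}[z^\ell]T_c^k\pi_c=Q\,\mu(y^k\varphi_1\cdots\varphi_N).
\]
This is \eqref{eq:Y} with $\varphi_c$ in place of $\rho_c$.

It remains to compare $\varphi_c$ with $Y/z_c$. Let $\Phi$ be the first exponential in \eqref{eq:WH}, for $f=y_c$. Then $[(1-y_c/y)\Phi]_{\ge0}=1$, so $\Phi=\sum_ky^{-k}T_c^k1$. Hence $[z^0]\Phi=y/Y$. Cutting a walk from $0$ to $1$ at its last visit to $0$, and subtracting $1$ afterwards, gives $[z^1]\Phi=(y/Y)[\varphi_c/Y]_{<0}$. Comparing with the exponential form of $\Phi$, we obtain
\begin{equation}\label{eq:spitzer}
\frac{Y'}Y=\sum_{k\ge0}\frac{[z^0]y_c^k}{y^{k+1}},\qquad \Big[\frac{\varphi_c}Y\Big]_{<0}=\sum_{k\ge1}\frac{[z^1]y_c^k}{ky^k}.
\end{equation}
By the change of variables $y=y_c(z)$ in residues, the two right-hand sides are $[z_c'/z_c]_{<0}$ and $[1/z_c]_{<0}$.

The first identity thus says that $\rho_c'/\rho_c\in\cO$. As $\rho_c$ is a unit of $R[[y]]$ modulo $Q$, it is a unit of $\cO$. The second one says that $\mu(\psi\varphi_c)=\mu(\psi\rho_c)$ for every $\psi\in\cO$. We may therefore replace the $\varphi_c$ by the $\rho_c$, one at a time, in the formula for $\beta_k$.
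\end{proof}

Equation \eqref{eq:Y} has the form of the classical limit of Nekrasov's equations for random partitions \cite{Nek16}.

\section{From constellations to spin systems}

\subsection{Tutte's equations}

We use the combinatorial form of Kazakov's auxiliary matrix \cite{Kaz88}. Since $J_{cc'}=b+a_c\mathbf 1_{c=c'}$, we may declare each edge either \emph{closed}, with weight $b$, or \emph{open}, with weight $a_c$. The latter is allowed only if both sides have the same spin $c$. Let $M_{c,k,l}$ count the maps whose root face has spin $c$ and degree $k+l$, and in which the last $l$ sides of the root face lie on closed edges. Then $M_{c,k,0}=M_{c,k}$, and $W_l=M_{c,0,l}$ does not depend on $c$. For $k,l\ge0$ we have
\begin{align}
M_{c,k+1,l}-M_{c,k,l+1}&=a_c\sum_jg_{c,j}M_{c,k+j-1,l}+a_c\sum_{i+j=k-1}M_{c,i,0}M_{c,j,l},\label{eq:tutte1}\\
\kappa W_{l+1}&=\sum_c\frac{M_{c,1,l}}{a_c}+\sum_{i+j=l-1}W_iW_j.\label{eq:tutte2}
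\end{align}
These equations are obtained as follows.
\begin{itemize}
\item After moving the root by one step, the left-hand side of \eqref{eq:tutte1} counts the maps of $M_{c,k+1,l}$ whose first side lies on an open edge. Removing this edge either absorbs a face of spin $c$, or disconnects the map. In the second case the edge is also one of the next $k$ sides.
\item Removing the closed root edge of a map counted by $W_{l+1}$ gives
\[ W_{l+1}=b\sum_{c,j}g_{c,j}M_{c,j-1,l}+b\sum_{i+j=l-1}W_iW_j. \]
Using \eqref{eq:tutte1} with $k=0$, we get \eqref{eq:tutte2}.
\end{itemize}
Given $W_0$, these equations have a unique solution in power series in the $g$'s. To see this, argue by induction on the degree in the $g$'s, and then on $k+l$. Equation \eqref{eq:tutte1} determines the differences $M_{c,k+1,l}-M_{c,k,l+1}$. Equation \eqref{eq:tutte2} then determines $W_{l+1}$, because $\kappa-\sum_c1/a_c=1/b\neq0$.

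The next lemma eliminates the mixed boundaries. Its coefficient ring is $\Bbbk[[t,g]]$ or $\Bbbk[[t,g]][\varepsilon]/(\varepsilon^2)$.

\begin{lemma}\label{lem:criterion}
Let $\omega_c(x)=\sum_{k\ge0}\omega_{c,k}x^{-k-1}$ and $f_c(x)=x-a_cG_c(x)-a_c\omega_c(x)$. For $j\in\{1,2\}$ and $l\ge0$ put
\[ I^{(j)}_{c,l}=-\frac{[x^{-j}]f_c^{\,l+1}}{(l+1)a_c^j}. \]
Suppose that $I_l=I^{(1)}_{c,l}$ does not depend on $c$, and that for all $l\ge0$
\begin{equation}\label{eq:criterion}
2\sum_cI^{(2)}_{c,l}=2\kappa I_{l+1}+(N-2)\sum_{i+j=l-1}I_iI_j .
\end{equation}
Then $\omega_{c,k}$ is the series $M_{c,k}$ with vertex weight $I_0$.
\end{lemma}

\begin{proof}
Define $F_c=\sum_{k,l\ge0}F_{c,k,l}\,x^{-k-1}y^{-l-1}$ by
\[ \log(1-a_cF_c)=\sum_{l\ge1}\frac{[f_c^l]_{<0}}{ly^l}. \]
By \eqref{eq:WH}, the series $(y-f_c)(1-a_cF_c)$ has no negative power of $x$. Extracting coefficients, this means that $F_{c,k,0}=\omega_{c,k}$ and that the $F_{c,k,l}$ satisfy \eqref{eq:tutte1}. The coefficients of $x^{-1}$ and $x^{-2}$ in the definition of $F_c$ give
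\[ F_{c,0,l}=I_l,\qquad \frac{F_{c,1,l}}{a_c}+\frac12\sum_{i+j=l-1}I_iI_j=I^{(2)}_{c,l}. \]
Hence \eqref{eq:criterion} is \eqref{eq:tutte2}, and we conclude by uniqueness.
\end{proof}

\subsection{Differentiating the constellations}

In this subsection $Q$, the $p_{c,r}$, the $s_c$ and a new variable $v$ are indeterminates, subject only to
\begin{equation}\label{eq:sv}
\sum_c s_c/a_c=\kappa v.
\end{equation}
We let $R$ be the $\Bbbk$-algebra generated by $v$, the $s_c$, the $p_{c,r}$ and the $p_{c,1}^{-1}$. The derivation $D$ acts on $\cA$ with $y$ fixed, and it preserves $\cO$. Set
\[ \xi_c=x_c(z_c(y))/a_c,\qquad \lambda_c=z_c'/z_c,\qquad \lambda=Y'/Y. \]

\begin{lemma}\label{lem:key}
We have $[\lambda_c]_{<0}=\lambda$, and $W=[\xi_c]_{<0}$ does not depend on $c$. Moreover, the following two series belong to $\cO$:
\begin{gather}
\sum_c\xi_c^2-(N-2)W^2-2\kappa(y+v)W,\label{eq:quad}\\
\sum_c\xi_c\lambda_c-(N-2)W\lambda-\kappa(y+v)\lambda.\label{eq:bil}
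\end{gather}
\end{lemma}

\begin{proof}
The series $x_c$ was defined so that $zx_c'(z)=-a_cDy_c(z)$. Applying $D$ to $y_c(z_c(y))=y$ therefore gives $\xi_c'=Dz_c/z_c$. Since $z_c=Y/\rho_c$, the negative parts of $\lambda_c$ and $\xi_c'$ are $\lambda$ and $DY/Y$. This proves the first assertions, with $W'=DY/Y$. Put
\[
S=W+\frac12\Big(\sum_c(\xi_c-W)-\kappa(y+v)\Big),\qquad L=\lambda+\frac12\sum_c(\lambda_c-\lambda).
\]
Expanding the products shows that \eqref{eq:quad} and \eqref{eq:bil} are congruent to $2S^2$ and $2SL$ modulo $\cO$.

Let $\Theta=Y+Q\rho/Y$ and $\Xi=Y-Q\rho/Y$. By \eqref{eq:Y} we have $\Theta\in\cO$, hence $\Delta=\Xi^2=\Theta^2-4Q\rho\in\cO$. Any derivation $\delta$ satisfies
\begin{equation}\label{eq:odd}
\Big(2\frac{\delta Y}Y-\frac{\delta(Q\rho)}{Q\rho}\Big)\,\Xi=2\,\delta\Theta-\Theta\,\frac{\delta(Q\rho)}{Q\rho}.
\end{equation}
The bracket equals $2L$ for $\delta=\partial_y$, and $2S'$ for $\delta=D$. So $L\Xi$ and $S'\Xi$ belong to $\cO$.

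We now integrate. For $h\in\cO$ we have $(h\Xi)'\,\Xi=h'\Delta+h\Delta'/2$. Modulo $Q$ we have $\Delta=y^2$, and this operator sends $y^j$ to $(j+1)y^{j+1}$. By induction on the power of $Q$, we can thus write $S'=(h\Xi)'+C_0/\Xi$ with $h\in\cO$ and $C_0\in R[[Q]]$. Since $\Res(1/\Xi)=1+O(Q)$, taking residues gives $C_0=0$. Hence $S=h\Xi+C$ with $C\in R[[Q]]$.

As $\Res L=1$ and $h\Xi L\in\cO$, we have $C=\Res(SL)$, which is half the residue of \eqref{eq:bil}. Now
\[ \Res(\xi_c\lambda_c)=\frac{[z^0]x_c}{a_c}=\frac{s_c}{a_c},\qquad \Res(W\lambda)=0,\qquad \Res((y+v)\lambda)=v+[z^0]y_c=v. \]
So $C=0$ by \eqref{eq:sv}. Finally, $S^2=h^2\Delta$ and $SL=h\,\Xi L$ belong to $\cO$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The first two equations of \eqref{eq:system} express $p_{c,r}-\mathbf 1_{r=1}$ and $s_c$ as combinations of the $g$'s. Since $\bH=Q\prod_cp_{c,1}+O(Q^2)$, the third one reads $t=Q/b$ plus terms of order at least $2$ in $Q$ and the $p_{c,r}-\mathbf 1_{r=1}$. The Jacobian matrix is thus invertible at the origin, and there is a unique solution. Put $v=b\sum_c[z^0]G_c(x_c)$. Then \eqref{eq:sv} holds, and
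\[ x_c(z)-a_cG_c(x_c(z))=v+y_c(z)+O(z^{-1}). \]
Define the Laurent series $f_c$ in $1/x$ by $f_c(x_c(z))=v+y_c(z)$. By the last display it has the form required in Lemma \ref{lem:criterion}, for some series $\omega_c$.

We change variables from $x$ to $z$, integrate by parts, and change variables from $z$ to $y$. This gives
\[ I^{(j)}_{c,l}=\frac1{j\,a_c^j}[z^{-1}]\,x_c^j\,(v+y_c)^l\,y_c'=\frac1j\Res\big((y+v)^l\xi_c^j\big), \]
where the right-hand side is computed in $R[[Q]]$ and then evaluated at the solution. By Lemma \ref{lem:key}, $I_l=\Res((y+v)^lW)$ does not depend on $c$. Expanding $W$ in powers of $1/(y+v)$ gives $\Res((y+v)^lW^2)=\sum_{i+j=l-1}I_iI_j$. So \eqref{eq:criterion} says that the product of \eqref{eq:quad} and $(y+v)^l$ has no residue, which is true. Moreover,
\[
I_0=-\frac1{a_c}[z^0]\,y_c\,zx_c'=\frac12D[z^0]y_c^2=D\sum_rp_{c,r}A_{c,r}=D\Big(Q\frac{\partial\bH}{\partial Q}\Big)=t.
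\]
Lemma \ref{lem:criterion} yields $M_{c,k}=\omega_{c,k}=-a_c^{-1}[x^{-1}]x^kf_c$, which is the second formula of \eqref{eq:answer}.

For the first formula, add $\varepsilon/(zx_c'(z))$, viewed as a series in $1/x$, to $\omega_c$, where $\varepsilon^2=0$. Then $I^{(j)}_{c,l}$ increases by
\[ \varepsilon\,a_c^{1-j}[z^0]\,x_c^{j-1}(v+y_c)^l=\varepsilon\Res\big((y+v)^l\xi_c^{j-1}\lambda_c\big). \]
For $j=1$ this does not depend on $c$, and $I_0$ becomes $t+\varepsilon$. The coefficient of $\varepsilon$ in \eqref{eq:criterion} says that the product of \eqref{eq:bil} and $(y+v)^l$ has no residue, which is again true. Lemma \ref{lem:criterion} now gives $\partial_t\omega_c=1/(zx_c')$. Hence $\partial_tM_{c,k}=[x^{-1}]x^k\partial_t\omega_c=[z^0]x_c^k$. \qed

\section{Nature of the generating functions}

\subsection{Colourings of triangulations}

Take $N=q$, all $a_c=1$, $b=(\nu-1)/q$, $t=qw$, and let triangles be the only non-root faces, with weight $1$. Let $B$ be the set of closed edges of a map with $V$ vertices, and $k(B)$ the number of components of this spanning subgraph. By Euler's formula $B$ cuts the sphere into $|B|-V+k(B)+1$ regions, and the spin is constant on each of them. The total weight of the map is therefore
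\[ w^V\sum_B(\nu-1)^{|B|}q^{k(B)}. \]
This is $w^V$ times the number of $q$-colourings of its \emph{vertices}, counted with a weight $\nu$ per monochromatic edge. (The same computation applies to other face degrees.)

\begin{proof}[Proof of Corollary \ref{cor:tutte}]
Take $\nu=0$, so that $\kappa=0$ and the rows of $J$ sum to $0$. Doubling the root edge shows that $\mathfrak T=M_{c,2}$. By symmetry, \eqref{eq:system} gives $s_c=0$, $p_{c,1}=1$ and $p_{c,2}=-1$.

A planar constellation of $q$ involutions has $2d-2$ cycles of length two in total, hence $e_d$ fixed points. Setting all $p_{c,1}=u$ and all $p_{c,2}=-1$ thus gives $\bH=\sum_d\eta_dQ^du^{e_d}$, and $D\bH=-\partial_u\bH$. At $u=1$ we get $t=-Q\partial_Q\partial_u\bH$ and $\partial_tM_{c,2}=2[z^{-1}]x_c=-\frac2q\partial_u^2\bH$. These are the stated formulas.

For $q=4$, the constellations are the transitive actions of the group
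\[ \langle\sigma_1,\dots,\sigma_4\mid\sigma_c^2,\ \sigma_1\sigma_2\sigma_3\sigma_4\rangle=\mathbb Z^2\rtimes\{\pm1\}. \]
By Riemann--Hurwitz, such an action is planar if and only if some $\sigma_c$ has a fixed point, that is, if and only if the stabilizer of a sheet is not contained in $\mathbb Z^2$. A subgroup of index $d$ of this kind is given by a sublattice of index $d$ and one of its $d$ cosets, and it yields $(d-1)!$ actions. So $\eta_d$ is the number of sublattices of index $d$, which is the sum of the divisors of $d$.
\end{proof}

In general $\eta_d$ is a polynomial in $q$. The values $\eta_1=1$, $\eta_2=\frac12\binom q2$ and $\eta_3=4\binom q4$ give $[w^4]\mathfrak T=q(q-1)(q-2)(4q-9)$, in agreement with Tutte's recurrence.

As a second check, take $q=3$ and any $\nu\neq1$. With $s=s_c$ and $u=1-2s$, Equations \eqref{eq:system} and \eqref{eq:D4} become
\[
\frac s\nu=s^2+2\kappa(Qu^2+2Q^2u)-4Qu-2Q^2,\qquad 3w=\kappa(Qu^3+6Q^2u^2+4Q^4)-3Qu^2-6Q^2u,
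\]
where $\kappa=3\nu/(\nu-1)$. For generic $\nu$ the first equation is a plane cubic, on which $w$ has three poles, of orders $3$, $4$ and $4$. This matches the genus $1$ and the degree $11$ found in \cite{BMN25} for $s=\partial_tM_{c,1}$.

\subsection{Differential equations for constellations}

\begin{proposition}\label{prop:DA}
Suppose that all $m_c\ge2$, and fix $K\geq1$. The series $A_{c,r}$ for $r\le K$, together with their partial derivatives of all orders in $Q$ and the $p_{c',r'}$ for $r'\le m_{c'}$, generate a field of finite transcendence degree.
\end{proposition}

The method is modelled on Dubrovin's treatment of the periods of a Frobenius manifold \cite{Dub96}. Put $n=2+\sum_c(m_c-1)$.

\begin{proof}
\emph{Branch points.} Rescaling $p_{c,r}$ by $\beta^r$ for one value of $c$ amounts to rescaling $Q$ in $\bH$, so we may set $p_{c,m_c}=1$. Up to relabelling, planar constellations with $d$ sheets are planar maps with $O(d)$ edges, and their number is at most exponential in $d$. Hence, for small $Q$, the series $y_c(z)$ converges for $|z|>C|Q|$.

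Choose the $p_{c,r}$ so that $p_{c,1}\neq0$ and so that the polynomials $\sum_rp_{c,r}z^r$ have altogether $n-2$ distinct non-zero critical values. Let $\mathbb D=\{|y|\le2r_0\}$ be a disc containing none of them. Let $r_1$ be so small that these polynomials have modulus less than $r_0/2$ for $|z|\le r_1$. For small $Q$, Rouch\'e's theorem shows the following.
\begin{itemize}
\item For $|y|\ge r_0$, the equation $y_c(z)=y$ has exactly $m_c$ solutions $z_{c,j}(y)$ with $|z|>r_1$. They collide only in pairs, at distinct simple critical values $u_3,\dots,u_n$ outside $\mathbb D$.
\item On the annulus $r_0\le|y|\le2r_0$ we can take $z_{c,1}=z_c$. The other solutions extend to non-vanishing holomorphic functions on $\mathbb D$.
\end{itemize}
By \eqref{eq:spitzer} and the residue theorem,
\[ \frac{Y'}Y=\frac1{2i\pi}\oint_{|z|=r_1}\frac{\mathrm dz}{z(y-y_c(z))}=\sum_j\frac{z_{c,j}'}{z_{c,j}}, \]
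so $Y=\pm\prod_jz_{c,j}$. Thus $\rho_c$ is holomorphic and non-vanishing on $\mathbb D$. By \eqref{eq:Y}, $\Theta$ and $\Delta$ are holomorphic on $\mathbb D$ too. For small $Q\ne0$, the function $\Delta$ has two simple zeros there, $u_1,u_2\sim\pm2(Q\prod_cp_{c,1})^{1/2}$. Finally, we introduce a small parameter $v$ by replacing $y$ with $y-v$ in all these functions.

\medskip\noindent\emph{Coordinates.} For large $y$ we have
\[ \log z_{c,j}=\log\zeta+\sum_{k\ge1}\theta_{c,k}\zeta^{-k},\qquad \theta_{c,k}=-\tfrac1k[z^0](v+y_c)^{k/m_c}, \]
where $\zeta$ runs over the $m_c$-th roots of $y$ as $j$ varies. The $\theta_{c,k}$ and the coefficients of $v+y_c$ are related by an invertible triangular polynomial change of variables, and $\theta_{c,m_c}=-v/m_c$. We take as coordinates the $n$ quantities $\log Q$, $v$ and $\theta_{c,k}$ for $k<m_c$. We denote by $\partial_\alpha$ the corresponding derivatives at fixed $y$.

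Let $X$ be the vector with entries $X_{c,j}=\log z_{c,j}-\mathbf 1_{c=1}\log Q$ and $X_0=\log Y$. As $y\to\infty$, up to errors $O(|y|^{-1-\epsilon})$ with $\epsilon=1/\max m_c$, the non-zero entries of $\partial_\alpha X$ are:
\begin{itemize}
\item $-1$ at the positions $(1,j)$, for the coordinate $\log Q$;
\item $\zeta^{-k}$ at the positions $(c,j)$, for the coordinate $\theta_{c,k}$;
\item $-1/(m_cy)$ at every $(c,j)$ and $-1/y$ at $0$, for the coordinate $v$.
\end{itemize}

\medskip\noindent\emph{Rational functions.} Let $B(X,X')=\sum_{c,j}X_{c,j}X'_{c,j}-(N-2)X_0X'_0$. For linear combinations $P,P'$ of first and second derivatives in $y$ and the coordinates, set $\langle P,P'\rangle=B(PX,P'X)$. This function is symmetric in the solutions $z_{c,j}$ for each $c$, hence single-valued for $|y|>r_0$.

Let $\mathbf e$ be the vector with entries $1$ at $0$ and at all $(c,1)$, and zeros elsewhere. Then $B(\mathbf e,\mathbf e)=2$, and $X-X_0\mathbf e$ is holomorphic on $\mathbb D$. Projecting along $\mathbf e$, we see that $\langle P,P'\rangle-2(PS_0)(P'S_0)$ is holomorphic on $\mathbb D$, where
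\[ S_0=\tfrac12B(X,\mathbf e)=\tfrac12\log\frac{Y^2}{Q\rho}. \]
By \eqref{eq:odd}, $PS_0$ is a meromorphic function divided by $\sqrt\Delta$. Therefore $\langle P,P'\rangle$ is a rational function of $y$, with poles only at the $u_i$.

Near $u_1$ and $u_2$, the relation $\cosh S_0=\Theta/(2\sqrt{Q\rho})$ shows that $S_0$ is a constant in $i\pi\mathbb Z$ plus the square root of a holomorphic function with a simple zero. Near the other $u_i$, the difference of the two colliding entries of $X$ is such a square root, and their sum is holomorphic. So near every $u_i$,
\[
\langle P,P'\rangle=(P\phi_i)(P'\phi_i)+\text{holomorphic},\qquad \phi_i=2\psi_i\sqrt{y-u_i}\,\big(1+O(y-u_i)\big),
\]
with $\psi_i\ne0$ depending only on the coordinates.

In particular, $\langle\partial_\alpha,\partial_\beta\rangle$ has simple poles, with residues $\psi_i^2\,\partial_\alpha u_i\,\partial_\beta u_i$. Let $\Gamma_1$ and $\Gamma_2$ be the matrices of its coefficients of $y^{-1}$ and $y^{-2}$ at infinity, and let $E=(\partial_\alpha u_i)_{i,\alpha}$. Then
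\[ \Gamma_1=E^{\mathsf T}\mathrm{diag}(\psi_i^2)E,\qquad \Gamma_2=E^{\mathsf T}\mathrm{diag}(u_i\psi_i^2)E. \]
By the list above, $\Gamma_1$ is constant and invertible: it pairs $\log Q$ with $v$, and $\theta_{c,k}$ with $\theta_{c,m_c-k}$. So $E$ is invertible, and $U=\Gamma_1^{-1}\Gamma_2=E^{-1}\mathrm{diag}(u_i)E$. The entries of $U$ are polynomials in the $\partial_\alpha\theta_{c,k}$ for $k\le2m_c$.

The matrix $C_\beta=E^{-1}\mathrm{diag}(\partial_\beta u_i)E$ commutes with $U$. Since $\partial_vu_i=1$, it sends the basis vector of $v$ to that of $\beta$. The former is a cyclic vector of $U$, because the $u_i$ are distinct. Hence the entries of $C_\beta$ are rational functions of those of $U$.

\medskip\noindent\emph{The differential system.} Let $P=\partial_\alpha\partial_\beta+\sum_\gamma(C_\beta)_{\gamma\alpha}\partial_y\partial_\gamma$. The terms in $(y-u_i)^{-3/2}$ cancel in $P\phi_i$, so that $P\phi_i=\tau_i(y-u_i)^{-1/2}+O(|y-u_i|^{1/2})$ for some $\tau_i$. Also, $PX=O(|y|^{-1-\epsilon})$ at infinity. For each $\gamma$, the residues $-\tau_i\psi_i\partial_\gamma u_i$ of $\langle P,\partial_\gamma\rangle$ therefore sum to zero. As $E$ is invertible, all $\tau_i$ vanish. Then $\langle P,\partial_\gamma\rangle$ has no pole and tends to $0$, so it is zero.

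By the list above, for large $y$ the $\partial_\gamma X$ form a basis of the $n$-dimensional space defined by $\sum_jX_{c,j}=X_0$ for $c\ge2$. Being orthogonal to this space, the vector $PX$ has entries $(PX)_{c,j}$ independent of $j$, and $\sum_j(PX)_{1,j}=0$. Since $\sum_j(PX)_{c,j}=(PX)_0$ for all $c$, we get $PX=0$. Extracting coefficients, we obtain for $k\ge1$
\[ \partial_\alpha\partial_\beta\,\theta_{c,k+m_c}=\frac k{m_c}\sum_\gamma(C_\beta)_{\gamma\alpha}\,\partial_\gamma\theta_{c,k}. \]
Consequently, for $K'\ge2\max m_c$, the field generated by $Q$ and by the $\theta_{c,k}$ and $\partial_\alpha\theta_{c,k}$ with $k\le K'$ is stable under all the $\partial_\alpha$. It is finitely generated, and it contains $A_{c,r}$ for $r\le K'-m_c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nature}}

It is enough to treat the case of indeterminate parameters. Indeed, suppose that we have a polynomial relation, and that we want to give a value $\pi_0$ to a parameter $\pi$. We first divide the relation by the largest possible power of $\pi-\pi_0$, and it then remains non-trivial at $\pi=\pi_0$. This applies to the $g$'s as well: when $g_{c,1}=g_{c,2}=0$, the series $M_{c,k}$ is a power series in $t$ with polynomial coefficients.

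A three-state system with indeterminate $J$ becomes of Potts type, with $b=1$ and $a_c\ne0$, over a quadratic extension of $\mathbb Q(J)$. A polynomial relation is a linear dependence between monomials, so its existence does not depend on the field of constants. We may thus apply Theorem \ref{thm:main}.

For the first item we may assume that all $m_c\ge2$. Take $K$ large, and evaluate at the solution of \eqref{eq:system} all the derivatives considered in Proposition \ref{prop:DA}. Together with $t$, the $g$'s, $Q$, the $s_c$ and the $p_{c,r}$, they generate a field of finite transcendence degree over $\Bbbk$. This field contains $M_{c,k}$ by \eqref{eq:answer}. Implicit differentiation of \eqref{eq:system} shows that it is stable under $\partial_t$. So the successive $t$-derivatives of $M_{c,k}$ are algebraically dependent.

For the second item, consider a constellation with $d$ sheets that contributes to $A_{c,r}$. It has $(N-2)d+2$ cycles in total, and at least $\sum_{c'}d/m_{c'}-r$ of them. Hence
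\[ d\Big(2-\sum_{c'}(1-1/m_{c'})\Big)\le2+r. \]
Under our assumption $d$ is bounded, so every $A_{c,r}$ is a polynomial. Then \eqref{eq:system} is a polynomial system with an invertible Jacobian matrix. Its solution is algebraic, and so is $M_{c,k}$ by \eqref{eq:answer}. \qed

\section{Comments and perspectives}

\paragraph{Gromov--Witten theory.}
For $N=3$ and $m_1=2$, the series $\bH$ counts planar maps with weights on both vertex and face degrees, a problem studied in \cite{KSW96}. Rossi \cite{Ros10} related the numbers counted by $\bH$ to the genus zero Gromov--Witten potential of a sphere with orbifold points of orders $m_1,\dots,m_N$. Proposition \ref{prop:DA} could presumably also be derived from his work and from \cite{Dub96}. We were led to Theorem \ref{thm:main} by looking for a Legendre-type transformation of this potential, in the sense of \cite{Dub96}. The proofs above do not use this connection.

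\paragraph{Limits of the solution.}
We expect that the condition $\sum_c(1-1/m_c)<2$ is also necessary for algebraicity when the parameters are generic, but we have not proved it. A generic four-state system is not of Potts type, and we do not know whether its generating function is differentially algebraic.

\paragraph{Decomposition of maps.}
Lemma \ref{lem:move} and the cutting of the walks are bijective, whereas the passage from constellations to maps is not. Equations \eqref{eq:system} have the shape of those that count blossoming trees, but they carry signs. It would be interesting to see the constellations directly in the maps, starting with the involutions of Corollary \ref{cor:tutte}.

\end{document}
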